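\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,geometry,hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\D}{\nabla}
\newcommand{\La}{\Delta}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}
\title[Sharp vanishing rates]{Sharp vanishing rates and optimal regularity of solutions to the fast diffusion equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge3$, $0<m<1$ and $m_s=\frac{n-2}{n+2}$. We study bounded nonnegative solutions of $u_t=\Delta u^m$ near a time $T$ at which they vanish, without any symmetry, boundary condition or prescribed tail. We prove that all such solutions satisfy an elliptic Harnack inequality up to time $T$, and the bound $u\le C(T-t)^{1/(1-m)}$, if and only if $m>m_s$. For the Yamabe exponent $m=m_s$ we prove a universal bound with the optimal logarithmic correction. For $m$ in an interval below $m_s$ we show that the optimal vanishing rate, and with it the optimal regularity of solutions, is given by the anomalous exponent of the self-similar solution of the second kind. For solutions in the whole space this exponent is optimal for $m$ near $m_s$ on both sides.
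\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge3$ and $0<m<1$. The fast diffusion equation
\begin{equation}\label{fde}
u_t=\La u^m
\end{equation}
is a model for diffusion in plasmas and in semiconductors. Its theory is organized by the two exponents
\[
m_s=\frac{n-2}{n+2}\qquad\mbox{and}\qquad m_c=\frac{n-2}{n}.
\]
When $m=m_s$, \eqref{fde} is the Yamabe flow of the metric $u^{\frac4{n+2}}dx^2$, up to a constant change of the time scale. Since the diffusivity $mu^{m-1}$ is infinite at $u=0$, a solution may vanish identically at a finite time $T$. Positive solutions are smooth, so it is only at such times that a bounded solution loses regularity. The subject of this paper is how slowly an \emph{arbitrary} bounded solution can vanish.

The vanishing rate is known for several classes of solutions. For the homogeneous Dirichlet problem with $m>m_s$ it is the separable rate $(T-t)^{1/(1-m)}$, by results of J.G.~Berryman, C.J.~Holland \cite{BH} and E.~DiBenedetto, Y.C.~Kwong, V.~Vespri \cite{DKV}. For $m=m_s$, V.A.~Galaktionov, J.R.~King \cite{GK} and Y.~Sire, J.~Wei, Y.~Zheng \cite{SWZ} obtained solutions of the Dirichlet problem which concentrate at an interior point and satisfy
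\begin{equation}\label{GK}
\max u(\cdot,t)=(c+o(1))\,(T-t)^{\frac{n+2}4}\,|\log(T-t)|^{\frac{n+2}{2(n-2)}},\qquad c>0.
\end{equation}
Much less is known for $m<m_s$; see the survey of M.~Bonforte and A.~Figalli \cite{BF}.

In the whole space, vanishing occurs for $m<m_c$ and is modelled on the self-similar solutions
\begin{equation}\label{selfsim}
(T-t)^\alpha f\big((T-t)^\beta x\big),\qquad \La f^m+\alpha f+\beta y\cdot\D f=0,\qquad \alpha=\frac{2\beta+1}{1-m}.
\end{equation}
If the initial value decays like $|x|^{-2/(1-m)}$, the rate depends on the next term of its expansion at infinity. This was studied by P.~Daskalopoulos, J.~King, N.~Sesum \cite{DS,DKS}, A.~Blanchet et al.\ \cite{BBDGV}, M.~Fila, J.L.~V\'azquez, M.~Winkler \cite{FVW}, and by K.M.~Hui and S.~Kim \cite{HK}, whose paper is our starting point. These results concern initial values which are close to, or ordered with, a self-similar solution.

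Rapidly decaying solutions behave differently. J.R.~King \cite{K} found, and L.A.~Peletier and H.~Zhang \cite{PZ} proved, the following (see also \cite{V,Hui}). For each $0<m<m_c$ there is exactly one pair $(\alpha,\beta)=(\alpha_*,\beta_*)$ for which \eqref{selfsim} has a positive radial profile with $f^m$ comparable to $(1+|y|)^{2-n}$. Moreover $\alpha_*>0$, and $\beta_*$ has the sign of $m-m_s$. This solution is said to be of the second kind, and no formula is known for its \emph{anomalous exponent} $\alpha_*$. V.A.~Galaktionov and L.A.~Peletier \cite{GP} proved convergence to it for radial solutions, and M.~del~Pino and M.~S\'aez \cite{dPS} did so without symmetry when $m=m_s$. We put
\begin{equation}\label{theta}
\theta=\theta(m)=-\frac{\beta_*}{\alpha_*},\qquad\mbox{so that}\qquad \frac1{\alpha_*}=1-m+2\theta .
\end{equation}

For local solutions, the Harnack inequality and the sharp derivative bounds were proved for $m>m_c$ in \cite{DiK,DKV}. The intrinsic Harnack inequality used there fails for $m\le m_c$. Its substitutes \cite{BV,DGV} have constants which depend on a ratio of integral norms of the solution, and this ratio is not controlled near the vanishing time. By the Bernstein method, X.~Xu \cite{X} bounded $\D\log u$ for bounded solutions when $m>\frac{n-1}{n+3}$. We know of no sharp estimate for general bounded solutions below this exponent. In dimension three this leaves the whole range $m\le m_c$.

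\medskip
Our first result identifies the threshold. We write $Q_R=B_R\times(-R^2,0]$. Since $A^{-1}u(rx,A^{1-m}r^2t)$ solves \eqref{fde} whenever $u$ does, there is no loss in assuming $0\le u\le1$ in $Q_2$.

\begin{thm}[Harnack inequality]\label{thm-harnack}
Let $n\ge3$ and $0<m<1$. The following are equivalent.
\begin{enumerate}[(a)]
\item $m>m_s$.
\item There is $C>0$ such that every solution $0\le u\le1$ of \eqref{fde} in $Q_2$ satisfies
\[
\sup_{B_1}u(\cdot,t)\le C\inf_{B_1}u(\cdot,t)\qquad\forall\, -1<t\le0 .
\]
\item There is $C>0$ such that every solution $0\le u\le1$ of \eqref{fde} in $Q_2$ with $u(\cdot,0)\equiv0$ satisfies $u\le C|t|^{1/(1-m)}$ in $Q_1$.
\end{enumerate}
\end{thm}

The next two theorems give the exact loss at and beyond the threshold. For $0<u\le1$ let
\begin{equation}\label{omega}
\omega(u)=\begin{cases}1&\mbox{if } m>m_s,\\ \big(\log (e/u)\big)^{-\frac1{n-2}}&\mbox{if } m=m_s,\\ u^{\theta}&\mbox{if } m<m_s.\end{cases}
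\end{equation}

\begin{thm}[Optimal regularity]\label{thm-reg}
There is $\ve_0=\ve_0(n)>0$ with the following property. Let $m_s-\ve_0<m<1$ and let $0\le u\le1$ be a solution of \eqref{fde} in $Q_2$. Then for all integers $i,l\ge0$,
\begin{equation}\label{reg}
|\D^i\partial_t^lu|\le C(n,m,i,l)\,u^{1-l(1-m)}\,\omega(u)^{-i-2l}\qquad\mbox{in }Q_1\cap\{u>0\}.
\end{equation}
In particular, if $m>m_s$, then $|\D u|\le Cu$ and $u^{1-m}$ is Lipschitz in $t$. If $m<m_s$, then $u^\theta$ is Lipschitz in $x$ and $u^{1/\alpha_*}$ is Lipschitz in $t$.
\end{thm}

\begin{thm}[Sharp local vanishing rates]\label{thm-rate}
Let $m$ and $u$ be as in Theorem \ref{thm-reg} and suppose that $u(\cdot,0)\equiv0$. Then in $Q_1$, with $C=C(n,m)$,
\[
u(x,t)\le\begin{cases}C|t|^{\frac1{1-m}}&\mbox{if } m>m_s,\\[1mm] C|t|^{\frac{n+2}4}\big(\log(e/|t|)\big)^{\frac{n+2}{2(n-2)}}&\mbox{if } m=m_s,\\[1mm] C|t|^{\alpha_*}&\mbox{if } m<m_s.\end{cases}
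\]
Each of the three rates is attained by some solution.
\end{thm}

In the whole space the logarithm disappears, and the anomalous exponent is optimal above $m_s$ as well.

\begin{thm}[Vanishing rates in the whole space]\label{thm-global}
Let $0\le u\le M$ be a solution of \eqref{fde} in $\R^n\times(0,T]$ with $u(\cdot,T)\equiv0$. Then the following holds, with constants depending only on $n$ and $m$.
\begin{enumerate}[(a)]
\item If $|m-m_s|<\ve_0$, then $u(x,t)\le CM(1-t/T)^{\alpha_*}$, and this rate is attained.
\item If $m_s<m<m_c$, then $u(x,t)\le CM(1-t/T)^{\alpha}$ for some $\alpha>\frac1{1-m}$.
\end{enumerate}
\end{thm}

\begin{remark}
\hspace{1cm}
\begin{enumerate}[(i)]
\item The function $\omega$ in \eqref{reg} cannot be replaced by one of larger order as $u\to0$, since this would improve the rates in Theorem \ref{thm-rate}.
\item Theorem \ref{thm-harnack} is consistent with the failure of the intrinsic Harnack inequality, because it uses a bound for $u$ during a fixed time in the past. For $m<m_c$ the Barenblatt solutions show that such a bound is needed.
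\item Theorem \ref{thm-global} assumes nothing about the tail. The tails considered in \cite{DKS,HK} give a continuum of rates faster than $(T-t)^{\alpha_*}$. By (a), for $m$ near $m_s$ no bounded initial value gives a slower one.
\item The number $\ve_0$ comes from a compactness argument and is not explicit. For $m\le m_s-\ve_0$ no exponent larger than $\alpha_*$ is possible in Theorem \ref{thm-rate}, but we do not prove that $\alpha_*$ itself is valid there.
\end{enumerate}
\end{remark}

We now describe the proof. Blowing up at a maximum of $\omega(u)|\D\log u|$, in the spirit of \cite{PQS}, gives an ancient solution on which $|\D\log u|$ attains a positive maximum. We show that there is no such solution if $m>m_s$, and that it is the shrinking sphere if $m=m_s$. For this we adapt the method of moving spheres of Y.Y.~Li, M.~Zhu and L.~Zhang \cite{LZhu,LZ}. Reflections were used for the compact Yamabe flow by R.~Ye \cite{Y} and in \cite{dPS}.

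Consequently, for $m$ near $m_s$, a counterexample must look like the solution of the second kind on a large ball. Outside that ball nothing is known about it. The main point is that no information is needed there. A concave truncation turns the unknown exterior into a nonnegative source, and such a source can only increase the length scale. Together with standard modulation of parameters (see e.g.\ \cite{CMR}) this gives a monotonicity formula. With it we follow the bubble backward in time until it violates the bound $u\le1$.

Section \ref{sec-profile} treats the profiles of the second kind, Section \ref{sec-liouville} the Liouville theorem, and Section \ref{sec-mono} the monotonicity formula. The theorems are proved in Section \ref{sec-main}. A comparison principle is given in the Appendix.

\begin{notation}
The following conventions are used throughout.
\begin{itemize}
\item A solution is a nonnegative continuous function satisfying \eqref{fde} in the sense of distributions. Bounded weak solutions are continuous \cite{Sa}, and solutions are smooth where they are positive \cite{LSU}.
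\item By raising the data by $\ve$, a solution is obtained on any smaller cylinder as a uniform limit of smooth positive solutions. Likewise a bounded solution in $\R^n$ is a locally uniform limit of smooth solutions with positive infimum. See \cite{DaK,DK,HP}.
\item We write $p=1/m$, $p_s=1/m_s$ and $v=u^m$, so that $\partial_tv^p=\La v$, and we also call $v$ a solution. An ancient solution is a smooth positive solution in $\R^n\times(-\infty,0]$.
\item $k=n(n-2)$, $V_0(y)=(1+|y|^2)^{-\frac{n-2}2}$ and $F_0=V_0^{p_s}$. Thus $-\La V_0=kF_0$, and $|\D\log V_0|\le\frac{n-2}2$ with equality exactly on $|y|=1$.
\end{itemize}
\end{notation}

\section{Self-similar profiles of the second kind}\label{sec-profile}

In this section $m$ is close to $m_s$ and all constants depend only on $n$.

\subsection{Profiles near the Yamabe exponent}
We need estimates which are uniform in $m$, so we include a short construction.

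\begin{lemma}\label{lem-profile}
For $m$ close to $m_s$ there are a number $\theta$ with the sign of $m_s-m$ and a smooth positive radial function $V$ such that, with $F=V^p$,
\begin{equation}\label{profile}
\La V+k(F-\theta y\cdot\D F)=0\quad\mbox{in }\R^n,\qquad V(0)=1 .
\end{equation}
Moreover $(1+|y|)^i|\D^i\log V|\le C$ for $i=1,2$. As $m\to m_s$ we have $\theta\to0$, and $V/V_0\to1$ and $(1+|y|)\D\log(V/V_0)\to0$ uniformly in $\R^n$.
\end{lemma}

\begin{proof}
For $Y(s)=s^{2-n}V(1/s)$ the equation becomes
\[
Y''+\frac{n-1}sY'+ks^{(n-2)(p-p_s)}\Big\{\big(1+\theta(n-2)p\big)Y^p+\theta s(Y^p)'\Big\}=0 .
\]
Solve \eqref{profile} for $0\le r=|y|\le1$, and solve the equation for $Y$ on $[0,1]$ with $Y(0)=c$, $Y'(0)=0$. Near $(m,\theta,c)=(m_s,0,1)$ both solutions are $C^1$ functions of $(\theta,c)$ with values in $C^1[0,1]$, continuously in $m$. Matching $V$ and $V'$ at $r=1$ gives two equations for $(\theta,c)$, which hold at $(m_s,0,1)$.

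An element $(\dot\theta,\dot c)$ of the kernel of their linearization gives a radial function $\dot V$ with $\dot V(0)=0$, $|\dot V|+|y||\D\dot V|=O(|y|^{2-n})$ and
\[
\La\dot V+kp_sV_0^{p_s-1}\dot V=k\dot\theta\,y\cdot\D F_0 .
\]
Let $Z_0=\frac{n+2}2+y\cdot\D\log F_0=\frac{n+2}2\,\frac{1-|y|^2}{1+|y|^2}$. Then $Z_0V_0$ solves the homogeneous equation and $\int Z_0F_0V_0\,dy=0$. Testing with $Z_0V_0$ gives $\dot\theta J=0$, where
\begin{equation}\label{J}
J=\int Z_0^2F_0V_0\,dy>0 .
\end{equation}
Hence $\dot\theta=0$, $\dot V=0$ and $\dot c=0$. The implicit function theorem gives $\theta$, $V$ and the stated convergence. The bound on the second derivatives follows from \eqref{profile}. Finally, testing \eqref{profile} with $\frac{n-2}2V+y\cdot\D V$ gives
\[
\Big(\frac{n-2}2-\frac n{p+1}\Big)\int V^{p+1}dy=\theta\,\big(m_sJ+o(1)\big),
\]
which determines the sign of $\theta$.
\end{proof}

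After a dilation, $F$ solves the profile equation in \eqref{selfsim} with $\alpha=(1-m+2\theta)^{-1}$ and $\beta=-\theta\alpha$. By the uniqueness result of \cite{PZ}, $\theta$ is the number in \eqref{theta}.

\subsection{The linearized operator}
Let $u$ be a smooth positive solution. Given a height $A(t)>0$, a scale $\lambda(t)>0$ and a center $\xi(t)\in\R^n$ of class $C^1$, we write
\begin{equation}\label{w-def}
u(x,t)=A\,F(y)\,w(y,\tau),\qquad y=\frac{x-\xi}\lambda,\qquad \frac{d\tau}{dt}=\frac k{A^{1-m}\lambda^2}.
\end{equation}
Put
\[
a=(a_0,a_1,a_2)=\Big(\frac{A_\tau}A+1,\ \frac{\lambda_\tau}\lambda+\theta,\ \frac{\xi_\tau}\lambda\Big)\in\R\times\R\times\R^n,
\qquad X_a=a_1y+a_2,\qquad \zeta_a=X_a\cdot\D\log F-a_0 ,
\]
and
\[
\cA=\frac1{kFV}\Div(V^2\D\,\cdot\,),\qquad \cR=1-\theta y\cdot\D\log F .
\]
Since $\La V=-kF\cR$, equation \eqref{fde} becomes
\begin{equation}\label{w-eq}
w_\tau=\cA w^m-\theta y\cdot\D w+\cR\,(w-w^m)+X_a\cdot\D w+\zeta_aw .
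\end{equation}
The solution of the second kind corresponds to $a\equiv0$, $w\equiv1$. The linearization there is
\[
\cL=m\cA-\theta y\cdot\D+(1-m)\cR=\frac m{k\sigma FV}\Div(\sigma V^2\D\,\cdot\,)+(1-m)\cR ,
\]
where $\sigma$ is the radial function with $\sigma(0)=1$ and $\D\log\sigma=-\frac{k\theta}m\frac FVy$. Since $F/V\le C(1+|y|)^{-3}$, we have $\sigma\to1$ uniformly as $m\to m_s$. The operator $\cL$ is symmetric with respect to $d\mu=\sigma FV\,dy$. We set
\[
\cE=\{\zeta_a:a\in\R^{n+2}\},\qquad Z=\frac2{1-m}+y\cdot\D\log F\in\cE,
\]
and, for $\phi\in C_c^\infty(\R^n)$,
\[
\|\phi\|^2=\int|\D(V_0\phi)|^2dy=\int \big(V_0^2|\D\phi|^2+kF_0V_0\phi^2\big)\,dy .
\]

\begin{lemma}\label{lem-linear}
For $m$ close to $m_s$ the following holds.
\begin{enumerate}[(a)]
\item $\cL\cE\subset\cE$, $|\cA\sigma|\le C|\theta|$, and
\[
|\zeta_a|+(1+|y|)|\D\zeta_a|+|\cA(\sigma\zeta_a)|\le C|a|,\qquad \int\zeta_a^2\,d\mu\ge c|a|^2 .
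\]
\item For $R\ge0$, $\mu(\{|y|\ge R\})\le C(1+R)^{2-n}$ and $\int_{|y|\ge R}\phi^2d\mu\le C(1+R)^{-1}\|\phi\|^2$.
\item If $\phi$ is orthogonal to $\cE$ in $L^2(\mu)$, then $-\int\phi\,\cL\phi\,d\mu\ge c\|\phi\|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\cL1=(1-m)\cR\in\cE$. Differentiating the solution of the second kind with respect to translations and to the scaling $r^{2/(1-m)}u(rx,t)$ gives $\cL\partial_i\log F=\theta\,\partial_i\log F$ and $\cL Z=0$. So $\cL\cE\subset\cE$, and hence $|\cA\zeta_a|\le C|a|$. The other pointwise bounds follow from Lemma \ref{lem-profile} and the identity $V^2\D\sigma=-\frac{k\theta}m\sigma FVy$.

Part (b) follows from $FV\le CV_0^2(1+|y|)^{-3}$ and Hardy's inequality
\begin{equation}\label{hardy}
\int V_0^2\phi^2(1+|y|)^{-2}dy\le C\|\phi\|^2 .
\end{equation}

Let $m=m_s$. Under stereographic projection, $\mu$ is a multiple of the volume of $S^n$, $\|\cdot\|$ is equivalent to the $H^1(S^n)$ norm, and $\cL=\frac4{n+2}(\frac1n\La_{S^n}+1)$. The map $a\mapsto\zeta_a$ is an isomorphism onto the spherical harmonics of degree at most one. The next eigenvalue of $-\La_{S^n}$ is $2(n+1)$. This gives (c) and the last bound in (a).

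As $m\to m_s$, the functions $\sigma V^2/V_0^2$, $\cR$, $\zeta_a$ and $(1+|y|)^2\sigma FV/V_0^2$ converge uniformly. By \eqref{hardy}, the quadratic form in (c) and the functionals $\phi\mapsto\int\phi\zeta_a\,d\mu$ converge uniformly on $\{\|\phi\|\le1\}$. Hence both bounds persist.
\end{proof}

\section{A Liouville theorem for ancient solutions}\label{sec-liouville}

In this section we study the blow-up limits which will appear in Section \ref{sec-main}.

\begin{lemma}[Compactness]\label{lem-compact}
Let $m_j\to m\in(0,1)$, $R_j\to\infty$ and $0\le\ve_j\to0$. Let $u_j$ be smooth positive solutions with exponent $m_j$ in $Q_{R_j}$ such that $\frac12\le u_j(0,0)\le2$ and
\[
|\D\log v_j|\le(L+\ve_j)\,e^{\ve_j|\log u_j|}.
\]
Then a subsequence converges in $C^\infty_{loc}(\R^n\times(-\infty,0])$ to an ancient solution with $|\D\log v|\le L$.
\end{lemma}

\begin{proof}
Integrating the hypothesis along segments shows that, for large $j$, an upper bound for $u_j(\cdot,t)$ at one point of a fixed ball gives an upper bound on the whole ball. So $u_j(\cdot,0)$ is locally bounded. By \eqref{HP} the local masses are bounded on bounded time intervals. Hence the $u_j$ are locally bounded, and then so are the $\D u_j$. Since $\partial_tu_j$ is bounded in $W^{-2,\infty}_{loc}$, the sequence is locally equicontinuous.

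A limit $u$ is a solution with $|\D u|\le (L/m)u$, so each $u(\cdot,t)$ is either positive or identically zero. If the latter occurs, let $t_*<0$ be the last such time. Comparison with small constants on $[t_*,0]$ by Lemma \ref{lem-comp} gives $u(0,0)=0$, a contradiction. Thus $u>0$, and the convergence is smooth by \cite{LSU}.
\end{proof}

\subsection{The critical radius}
For a positive continuous function $g$ on $\R^n$ let
\[
g_{x,r}(y)=\Big(\frac r{|y-x|}\Big)^{n-2}g\Big(x+\frac{r^2(y-x)}{|y-x|^2}\Big),
\]
\[
\Lambda[g](x)=\sup\big\{r\ge0:\ g_{x,s}\le g\ \mbox{ in }\R^n\setminus B_s(x)\quad\forall\, 0<s\le r\big\}.
\]
For fixed $x$, $\Lambda[g](x)$ is upper semicontinuous under locally uniform convergence of $g$. Comparison at infinity gives $\Lambda[V_0(\cdot/\ell)](0)\le\ell$. If $g$ is superharmonic, the maximum principle gives
\begin{equation}\label{superh}
|y|^{n-2}g(y)\ge R^{n-2}\min_{\partial B_R}g\qquad\forall\,|y|\ge R .
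\end{equation}
The next lemma is standard in the method of moving spheres, cf.\ \cite{LZ}.

\begin{lemma}\label{lem-radius}
Let $g\in C^1(\R^n)$ be positive and superharmonic.
\begin{enumerate}[(a)]
\item If $|\D\log g|\le\frac{n-2}{2r}$ in $B_r(x)$, then $\Lambda[g](x)\ge r/e$.
\item If $\Lambda[g]\ge r$ on $\partial B_r(y)$, then $|\D\log g(y)|\le\frac{n-2}{2r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x=0$ and $s\le r/e$. The function $|y|^{(n-2)/2}g(y)$ is nondecreasing along rays in $B_r$, so $g_{0,s}\le g$ in $B_r\setminus B_s$. For $|y|\ge r$ use \eqref{superh} and $\sup_{B_r}g\le e^{n-2}\inf_{B_r}g$.

(b) Let $|\nu|=1$ and $x=y-r\nu$. Then $0\le\partial_\nu(g-g_{x,r})(y)=2\partial_\nu g(y)+\frac{n-2}rg(y)$.
\end{proof}

For an ancient solution $v$ we write $\Lambda(x,t)=\Lambda[v(\cdot,t)](x)$.

\begin{lemma}[Monotonicity]\label{lem-monotone}
Let $m\ge m_s$ and let $v$ be an ancient solution. Then $v_t\le0$, each $v(\cdot,t)$ is superharmonic, and $\Lambda(x,t)$ is nondecreasing in $t$.
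\end{lemma}

\begin{proof}
We use the scaling argument of \cite{BC}. By Lemma \ref{lem-comp}, for $s>1$ and $t>t_1$ we have $u(x,t)\le s^{1/(1-m)}u(x,t_1+(t-t_1)/s)$. Differentiating at $s=1$ gives $u_t\le u/((1-m)(t-t_1))$. Letting $t_1\to-\infty$ we get $\La v=u_t\le0$.

The function $z=v_{x,r}$ satisfies
\begin{equation}\label{kelvin}
\La z=b(y)\,\partial_tz^p,\qquad b(y)=\Big(\frac r{|y-x|}\Big)^{(n-2)(p_s-p)} .
\end{equation}
Outside $B_r(x)$ we have $b\le1$ and $z_t\le0$, so $\partial_tz^p\le\La z$. Since $z=v$ on $\partial B_r(x)$, Lemma \ref{lem-comp} shows that the inequality $z\le v$ is preserved in time.
\end{proof}

\subsection{Rigidity}

\begin{lemma}\label{lem-rigid}
Let $m\ge m_s$ and let $v$ be an ancient solution with $\Lambda\ge1$ in $\R^n\times(-\infty,0]$. Suppose that there are positive superharmonic functions $g_i\in C^1(\R^n)$ with $g_i\to v(\cdot,0)$ in $C^1_{loc}$ and $\limsup_i\Lambda[g_i](0)\le1$. Then $m=m_s$ and $v(\cdot,0)$ is a multiple of $V_0$.
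\end{lemma}

\begin{proof}
There are $r_i>0$ and $|y_i|>r_i$ with $\limsup r_i\le1$ and
\begin{equation}\label{violate}
(g_i)_{0,r_i}(y_i)>g_i(y_i).
\end{equation}
By Lemma \ref{lem-radius}(a) we may assume $r_i\to r\in(0,1]$. Let $z=v_{0,r}$. Then $z\le v$ for $|y|\ge r$, $t\le0$.

\medskip
\noindent{\bf Step 1.} We claim that $z\equiv v$. Suppose not. By the strong maximum principle and Hopf's lemma there is $t_1<0$ such that
\begin{equation}\label{strict}
v>z\quad\mbox{for }|y|>r,\ t_1\le t\le0,\qquad y\cdot\D(v-z)>0\quad\mbox{for }|y|=r,\ t=0 .
\end{equation}
We show that also
\begin{equation}\label{strict-inf}
\liminf_{|y|\to\infty}|y|^{n-2}v(y,0)>r^{n-2}v(0,0).
\end{equation}
If $v_t(0,0)=0$, then $v_t\equiv0$ by the strong maximum principle. In that case $v$ is positive and harmonic, hence constant, and \eqref{strict-inf} holds. So we may assume that $v_t(0,t)<0$ for $t_1\le t\le0$. Consider
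\[
\psi=(t-t_1/2)|y|^{2-n}+B|y|^{-n}\qquad\mbox{for }|y|\ge R,\ t_1\le t\le0,
\]
where $R>r$ and $0<BR^{-2}\le|t_1|/2$. Then $\psi(\cdot,t_1)\le0$ and $|\psi|\le|t_1||y|^{2-n}$. Since $z_t\le0$ and $z\le C|y|^{2-n}$, \eqref{kelvin} gives on $\{\psi>0\}$, for $0<\ve\le1$,
\[
\partial_t(z+\ve\psi)^p-\La(z+\ve\psi)\le(1-b)\,\partial_tz^p+C_0\ve|y|^{-(n-2)p}-2nB\ve|y|^{-n-2},
\]
with $C_0$ independent of $B$, $R$ and $\ve$. Take $B=C_0$. If $p=p_s$, the right hand side is negative. If $p<p_s$ and $R$ is large, then $(1-b)\partial_tz^p\le-c|y|^{-(n-2)p}$, so it is negative for small $\ve$. For small $\ve$ we also have $z+\ve\psi>0$, and $z+\ve\psi\le v$ on $|y|=R$ by \eqref{strict}. As $\{z+\ve\psi>v\}\subset\{\psi>0\}$, Lemma \ref{lem-comp} gives $z+\ve\psi\le v$. This proves \eqref{strict-inf}.

If $\{y_i\}$ has a bounded subsequence, \eqref{violate} contradicts \eqref{strict}. If $|y_i|\to\infty$, then \eqref{violate} and \eqref{superh} give $r^{n-2}v(0,0)\ge R^{n-2}\min_{\partial B_R}v(\cdot,0)$ for every $R$, contradicting \eqref{strict-inf}. The claim follows.

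\medskip
\noindent{\bf Step 2.} Comparing $v_{0,1}\le v=v_{0,r}$ at infinity gives $r=1$. If $p<p_s$, then \eqref{kelvin} and $z\equiv v$ give $v_t\equiv0$. Then $v$ is constant, which is impossible because $z$ decays. Hence $m=m_s$.

Fix $t=0$ and $|y|>1$, and let $y^*=y/|y|^2$. The function $x\mapsto v(y)-v_{x,1}(y)$ is nonnegative near $x=0$ and vanishes there. So its gradient vanishes at $x=0$, which means $\D v(y)=|y|^{2-n}(\D v)(y^*)$. Differentiating $v(y)=|y|^{2-n}v(y^*)$ in the radial direction and inserting this identity, we get
\[
v_r(y)=-\frac{n-2}{|y|}v(y)-|y|^{-2}v_r(y).
\]
Thus $v/V_0$ is constant along rays for $|y|>1$, and by inversion along whole rays. Since it is continuous at the origin, it is constant.
\end{proof}

\begin{thm}[Liouville theorem]\label{thm-liouville}
Let $v$ be an ancient solution with $|\D\log v|\le\frac{n-2}2$.
\begin{enumerate}[(a)]
\item If $m>m_s$, then $v$ is constant.
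\item Let $m=m_s$. Suppose that either $|\D\log v|=\frac{n-2}2$ at some point at time $0$, or $\limsup_i\Lambda(x_i,0)\le1$ for some bounded sequence $\{x_i\}$. Then $v(\cdot,0)$ is a multiple of a translate of $V_0$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\Lambda_0=\inf\Lambda(x,t)$. By Lemma \ref{lem-radius}, $\Lambda_0\ge1/e$, and $v$ is constant if $\Lambda_0=\infty$. Suppose $\Lambda_0<\infty$. Choose $(y_i,t_i)$ with $\Lambda(y_i,t_i)\to\Lambda_0$ and let $A_i=u(y_i,t_i)$. By Lemma \ref{lem-compact}, a subsequence of
\[
A_i^{-1}u\big(y_i+\Lambda_0x,\ t_i+A_i^{1-m}\Lambda_0^2t\big)
\]
converges to an ancient solution. Lemma \ref{lem-rigid} applies to the limit, the $g_i$ being the $m$-th powers of these functions at time $0$. Hence $m=m_s$, which proves (a). Moreover $\max|\D\log V_0|\le\frac{n-2}2\Lambda_0$, so $\Lambda_0\ge1$.

By Lemma \ref{lem-radius}(b) with $r\downarrow1$, the first hypothesis in (b) implies the second. Under the second we may assume $x_i\to0$ after a translation. Then Lemma \ref{lem-rigid} applies with $g_i=v(\cdot+x_i,0)$.
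\end{proof}

\section{A monotonicity formula near the self-similar profile}\label{sec-mono}

In this section $u$ is a smooth positive solution in $B_\rho\times I$, where $I$ is an interval. We fix a small $\delta>0$ and take $|m-m_s|$ small depending on $\delta$. In particular $|\theta|\le\delta$. The constants $c$, $C$, $C_1$ and those implied by $O(\cdot)$ depend only on $n$, and not on $\delta$.

Let $P$ be a smooth concave function with $P(w)=w-1$ for $w\le1+\delta$ which is constant for $w\ge1+2\delta$. Let $\chi\in C_c^\infty(B_\rho)$ satisfy $0\le\chi\le1$, $\chi=1$ in $B_{\rho/2}$ and $|\D^i\chi|\le C\rho^{-i}$ for $i=1,2$. We regard $\chi$ as a function of $y$ through $x=\xi+\lambda y$. With $w$ as in \eqref{w-def} we put
\[
\phi=\chi P(w),\qquad E=\frac12\int\phi^2d\mu,\qquad \Gamma=\log\frac\lambda{A^\theta},\qquad \kappa=\Big(\frac\lambda\rho\Big)^{n-2}.
\]
Note that $\Gamma$ is constant along the solution of the second kind. We call $(A,\lambda,\xi)$ \emph{admissible} at time $t$ if $|\xi|\le\rho/4$, $\lambda\le\delta\rho/4$ and
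\begin{equation}\label{close}
|w-1|\le\delta\qquad\mbox{for }|y|\le1/\delta .
\end{equation}
In this case $\chi=1$ for $|y|\le1/\delta$, and $-1\le\phi\le2\delta$ everywhere. By Lemma \ref{lem-linear}(b),
\begin{equation}\label{small}
E\le\int|\phi|\,d\mu\le C\delta,\qquad \mu(\{\chi\ne1\})\le C\kappa .
\end{equation}

We choose the parameters so that
\begin{equation}\label{orth}
\int\phi\, z\,d\mu=0\qquad\forall z\in\cE .
\end{equation}
At a fixed time, the derivative of $\phi$ with respect to $(\log A,\log\lambda,\xi)$ in the direction $(a_0,a_1,\lambda a_2)$ is
\[
\cM a=X_a\cdot\D\phi+\chi\, wP'(w)\,\zeta_a .
\]
Integrating the first term by parts and using \eqref{close} and \eqref{small}, we find for admissible parameters and $z$ in a bounded subset of $\cE$ that
\begin{equation}\label{matrix}
\int z\,\cM a\,d\mu=\int z\,\zeta_a\,d\mu+O(\delta|a|).
\end{equation}
So, by Lemma \ref{lem-linear}(a), the implicit function theorem applies to \eqref{orth} at any admissible solution.

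\begin{prop}[Monotonicity formula]\label{prop-mono}
Let $\delta$ be small enough, depending only on $n$. Suppose that $(A,\lambda,\xi)(t)$ is of class $C^1$, is admissible and satisfies \eqref{orth} for all $t\in I$. Then
\begin{equation}\label{mono}
\frac d{d\tau}\big(\Gamma-C_1E\big)\ge c\,\big(|a|+E\big)-C\kappa .
\end{equation}
\end{prop}

\begin{proof}
Let $\Psi(w)=\int_1^wms^{m-1}P'(s)\,ds$. Since $\chi$ depends only on $x$, we have $\chi_\tau=(X_a-\theta y)\cdot\D\chi$. Multiplying \eqref{w-eq} by $\chi P'(w)$ gives
\begin{equation}\label{phi-eq}
\phi_\tau=\chi\cA\Psi(w)-\theta y\cdot\D\phi+\chi\cR P'(w)(w-w^m)+\cM a+H,
\end{equation}
where
\[
H=-\frac{mV}{kF}\,\chi P''(w)\,w^{m-1}|\D w|^2\ \ge0 .
\]
The function $H$ vanishes unless $1+\delta<w<1+2\delta$. In particular it is supported in $\{|y|\ge1/\delta\}$. Let $h=\int H\,d\mu$. No upper bound for $h$ will be used.

On the support of $\D\chi$, $|y|$ is comparable to $\rho/\lambda$. So whenever $|g|+|y||\D g|\le C$,
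\begin{equation}\label{cutoff}
\int\big|\Div\big(V^2\D(g\chi)\big)-\chi\Div(V^2\D g)\big|\,dy+\int\big|\Div(gV^2\D\chi)\big|\,dy\le C\kappa,
\end{equation}
and the same holds with $\chi^2$ in place of $\chi$.

\medskip
\noindent{\bf Step 1.} We first estimate the parameters. For all $w>0$,
\[
|\Psi-mP|\le CP^2,\qquad |P'(w)(w-w^m)-(1-m)P|\le CP^2+C\delta^{-1}P^2\,\mathbf 1_{\{w>1+\delta\}} .
\]
By \eqref{close}, \eqref{small} and Lemma \ref{lem-linear}(b) with $R=1/\delta$, the $\mu$-integrals of both right hand sides over $\{\chi>0\}$ are at most $C(\|\phi\|^2+\kappa)$. Here we used that $\delta^{-1}P^2\le4\delta$ when $w>1+\delta$.

Let $z$ lie in a bounded subset of $\cE$. By \eqref{cutoff} and Lemma \ref{lem-linear}(a),
\[
\int z\chi\,\cA\Psi\,d\mu=\frac1k\int\Psi\Div\big(V^2\D(\sigma z\chi)\big)dy=m\int z\,\cA\phi\,d\mu+O(\|\phi\|^2+\kappa).
\]
Now test \eqref{phi-eq} with $z$. The left hand side gives zero by \eqref{orth}. The linear terms give $\int z\cL\phi\,d\mu=\int\phi\cL z\,d\mu=0$. By \eqref{matrix} we are left with
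\begin{equation}\label{projection}
\int z\,(\zeta_a+H)\,d\mu=O\big(\|\phi\|^2+\kappa+\delta|a|\big).
\end{equation}
Taking $z=\zeta_a/|a|$ we obtain, for small $\delta$,
\begin{equation}\label{a-bound}
|a|\le C\big(h+\|\phi\|^2+\kappa\big).
\end{equation}

Next take $z=Z$. When $m=m_s$ we have $\int Z\zeta_a\,d\mu=Ja_1$, with $J$ as in \eqref{J}. Since $\Gamma_\tau=a_1-\theta a_0$, it follows that $\int Z\zeta_a\,d\mu=J\Gamma_\tau+O(\delta|a|)$ for $m$ close to $m_s$. As $Z$ is uniformly close to $Z_0$, we have $Z\le-1$ on the support of $H$. Hence \eqref{projection} and \eqref{a-bound} give
\begin{equation}\label{Gamma}
\Gamma_\tau\ge ch-C\big(\|\phi\|^2+\kappa\big).
\end{equation}

\medskip
\noindent{\bf Step 2.} We now test \eqref{phi-eq} with $\phi$. Let $\Xi(w)=\int_1^wP\Psi'\,ds$, so that $0\le\Xi\le CP^2$. Then
\[
\int\phi\chi\,\cA\Psi\,d\mu=-\frac mk\int\sigma V^2\chi^2w^{m-1}|\D P(w)|^2dy+\frac1k\int\Xi\,\Div\big(V^2\D(\sigma\chi^2)\big)dy .
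\]
The last term is $O(\delta\|\phi\|^2+\kappa)$ by \eqref{cutoff} and Lemma \ref{lem-linear}. In the first term, $w^{m-1}\ge1-2\delta$ wherever $\D P(w)\ne0$, and
\[
\chi^2|\D P(w)|^2=|\D\phi|^2-\D\chi\cdot\D\big(\chi P(w)^2\big).
\]
After an integration by parts, the term containing $\D\chi$ contributes $O(\kappa)$. Therefore
\[
\int\phi\chi\,\cA\Psi\,d\mu\le-\frac mk\int\sigma V^2|\D\phi|^2dy+C\delta\|\phi\|^2+C\kappa .
\]
We have $|P'(w)(w-w^m)|\le C|P(w)|$ for all $w$. Splitting at $|y|=1/\delta$ and using Lemma \ref{lem-linear}(b),
\[
\int\phi\chi\cR P'(w)(w-w^m)\,d\mu=(1-m)\int\cR\phi^2d\mu+O(\delta\|\phi\|^2).
\]
By integration by parts and \eqref{small}, the terms $\theta y\cdot\D\phi$ and $\cM a$ contribute $O(\delta\|\phi\|^2+\delta|a|)$. Finally $\int\phi H\,d\mu\le2\delta h$. By Lemma \ref{lem-linear}(c) and \eqref{a-bound} we conclude that, for small $\delta$,
\begin{equation}\label{energy}
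E_\tau\le-c\|\phi\|^2+C\delta h+C\kappa .
\end{equation}

Choose $C_1$ large and then $\delta$ small. Then \eqref{Gamma} and \eqref{energy} give
\[
(\Gamma-C_1E)_\tau\ge c\big(h+\|\phi\|^2\big)-C\kappa .
\]
This implies \eqref{mono}, by \eqref{a-bound} and the bound $E\le C\|\phi\|^2$.
\end{proof}

\section{Regularity and vanishing rates near the extinction time}\label{sec-main}

\subsection{The gradient estimate}
All the theorems will be deduced from the following proposition.

\begin{prop}\label{prop-grad}
There is $\ve_0=\ve_0(n)>0$ such that the following holds.
\begin{enumerate}[(a)]
\item If $m_s-\ve_0<m<1$, every smooth solution $0<u\le1$ in $\overline{Q_1}$ satisfies $\omega(u)|\D\log u|\le C(n,m)$ at $(0,0)$.
\item If $|m-m_s|<\ve_0$, every smooth solution $u\le1$ in $\R^n\times[-1,0]$ with $\inf u>0$ satisfies $u^\theta|\D\log u|\le C(n,m)$ at $(0,0)$.
\end{enumerate}
\end{prop}

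\begin{proof}
If not, one of four cases occurs. In each we define exponents $m_j$ and weights $\omega_j$ on $(0,2]$ for $j\ge2$. We write $\theta_j=\theta(m_j)$ in the last two.

\smallskip
\noindent{\bf Case 1}: (a) fails for some $m>m_s$. Let $m_j=m$ and $\omega_j=1$.

\noindent{\bf Case 2}: (a) fails for $m=m_s$. Let $m_j=m_s$ and $\omega_j(u)=(j+\log(1/u))^{-1/(n-2)}$. For fixed $j$ this weight is comparable to $\omega$.

\noindent{\bf Case 3}: (a) fails for a sequence $m_j<m_s$ with $m_j\to m_s$. Let $\omega_j(u)=u^{\theta_j}$.

\noindent{\bf Case 4}: (b) fails for a sequence $m_j\to m_s$, possibly constant. Let $\omega_j(u)=u^{\theta_j}$.
\smallskip

In all cases there are $c,C>0$ such that, for large $j$,
\begin{equation}\label{slow}
\sup_{0<A\le2}\Big|\frac{A\omega_j'(A)}{\omega_j(A)}\Big|=o(1),\qquad A^{1-m_j}\omega_j(A)^2\le CA^c\quad\forall\,0<A\le2 .
\end{equation}
Here and below $o(1)$ refers to $j\to\infty$, and we pass to subsequences freely.

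\medskip
\noindent{\bf Step 1.} We select the blow-up points. Let $G=\frac2{n-2}\omega_j(u)|\D\log v|$. Choose a solution $u_j$ with $G(0,0)\ge j^2$, and in Case 3 with $G(0,0)\ge j^2/\theta_j$. Let $D_j=1$ in Cases 1--3. In Case 4, $D_j\ge1$ will be large depending on $u_j$.

Let $d(x,t)=\min\{1-|x|/D_j,\sqrt{1+t}\}$ and let $(x_j,t_j)$ maximize $dG$ on $\overline{B_{D_j}}\times[-1,0]$. Denote by $d_j$ and $G_j$ the values of $d$ and $G$ there, so that $d_jG_j\ge G(0,0)$. With $\rho_j=D_jd_j/j$ we have
\begin{equation}\label{G-bound}
G\le(1-1/j)^{-1}G_j\qquad\mbox{in }B_{\rho_j}(x_j)\times[t_j-d_j^2/j,\,t_j].
\end{equation}
Translate so that $x_j=0$, and put
\[
r_j(A)=\frac{\omega_j(A)}{G_j},\qquad \eta_j=\frac j{D_jd_jG_j},\qquad b_j=\frac12\inf u_j .
\]
Then $\eta_j\le1/(jD_j)$, and $\eta_j\le\theta_j/j$ in Case 3. Hence, if $D_j$ is large enough in Case 4,
\begin{equation}\label{room}
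\frac{r_j(A)}{\rho_j}=\eta_j\omega_j(A)=o(1)\qquad\mbox{uniformly for }b_j\le A\le2,
\end{equation}
\begin{equation}\label{summable}
\eta_j^{n-2}\int_{b_j}^6A^{(n-2)\theta_j-1}dA=o(1)\qquad\mbox{in Cases 3 and 4.}
\end{equation}

Suppose that $|x_j'|\le\rho_j/4$, $t_j-d_j^2/(2j)\le t_j'\le t_j$ and $\frac12\le u_j(x_j',t_j')/A_j\le2$. By \eqref{slow}--\eqref{room}, Lemma \ref{lem-compact} applies to
\[
A_j^{-1}u_j\big(x_j'+r_j(A_j)x,\ t_j'+A_j^{1-m_j}r_j(A_j)^2t\big).
\]
It gives an ancient solution with $|\D\log v|\le\frac{n-2}2$. We call it the blow-up at $(x_j',t_j')$ with height $A_j$.

The blow-up at $(0,t_j)$ with height $u_j(0,t_j)$ satisfies $|\D\log v(0,0)|=\frac{n-2}2$. In Case 1 this contradicts Theorem \ref{thm-liouville}(a). In the other cases, by Theorem \ref{thm-liouville}(b), $v(\cdot,0)$ is a multiple of a translate of $V_0$.

\medskip
\noindent{\bf Step 2.} We follow this bubble backward in time. We use Section \ref{sec-mono} with $u=u_j$, $\rho=\rho_j$ and a fixed small $\delta$, and we drop the index $j$ on the parameters. Let
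\[
\gamma=\log\frac\lambda{r_j(A)} .
\]
By Step 1 and \eqref{slow}, at time $t_j$ there are parameters with $w\to1$ locally uniformly, $\gamma=o(1)$ and $|\xi|=O(\lambda)$. The integrals in \eqref{orth} are then $o(1)$. By \eqref{matrix} and the inverse function theorem, a relative change of size $o(1)$ in the parameters achieves \eqref{orth}. If we normalize $\tau=0$ at $t=t_j$, then $\gamma(0)=o(1)$ and $E(0)=o(1)$.

Continue these parameters backward by the implicit function theorem, as long as they are admissible, $t\ge t_j-d_j^2/(2j)$, and
\begin{equation}\label{boot}
|\gamma|\le1,\qquad \int_\tau^0|a|\,d\tau'\le1 .
\end{equation}
Since $A_\tau/A=a_0-1$, we have $e^{-1}\le A(\tau)/(A(0)e^{-\tau})\le e$ during this time. On the other hand $b_j\le A\le2$, by \eqref{close} and the bound $u_j\le1$. So the continuation stops at a finite $\tau_j^*<0$. By \eqref{boot} the parameters extend to $\tau_j^*$, and one of the constraints becomes an equality there. We show that it is \eqref{close}.

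By \eqref{room} and \eqref{boot}, $\lambda=o(\rho_j)$ and $|\xi|\le|\xi(0)|+\sup\lambda=o(\rho_j)$. By \eqref{w-def} and \eqref{slow}, the elapsed time is
\[
\frac1k\int_{\tau_j^*}^0A^{1-m_j}\lambda^2d\tau\le CG_j^{-2}\int_{\tau_j^*}^0A^c\,d\tau\le CG_j^{-2}=o(d_j^2/j).
\]
So the constraints on $\lambda$, $\xi$ and $t$ are strict.

Next, $\kappa\le(e\eta_j\omega_j(A))^{n-2}$. In Cases 3 and 4, $\gamma-\Gamma$ is constant, and $\int_{\tau_j^*}^0\kappa\,d\tau=o(1)$ by \eqref{summable}. In Case 2 we have $\Gamma=\log\lambda$ and, for large $j$,
\[
(\gamma-\Gamma)_\tau=\frac{\omega_j(A)^{n-2}}{n-2}\,(1-a_0)\ge C\kappa-o(1)|a|,
\]
where $C$ is the constant in \eqref{mono}. In all three cases, integration of \eqref{mono} gives
\begin{equation}\label{key}
\gamma(\tau)+c\int_\tau^0(|a|+E)\,d\tau'\le C_1E(\tau)+o(1)\qquad\forall\,\tau_j^*\le\tau\le0,
\end{equation}
with $c$ and $C_1$ independent of $\delta$.

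By \eqref{slow} and \eqref{G-bound}, $|\D_y\log(Vw^{m_j})|\le(1+o(1))\frac{n-2}2e^\gamma$ for $|y|\le2$. By \eqref{close}, $\log(Vw^{m_j})$ drops by $\frac{n-2}2\sqrt\delta+O(\delta)$ between $|y|=1$ and $|y|=1+\sqrt\delta$. Hence $\gamma\ge-C\sqrt\delta$. Together with \eqref{key} and \eqref{small} this gives, for $\delta$ small and $j$ large,
\begin{equation}\label{improved}
|\gamma|+\int_{\tau_j^*}^0(|a|+E)\,d\tau\le C\sqrt\delta<1 .
\end{equation}
So \eqref{boot} is strict as well, and therefore
\begin{equation}\label{exit}
\max_{|y|\le1/\delta}|w(y,\tau_j^*)-1|=\delta .
\end{equation}

\medskip
\noindent{\bf Step 3.} Let $\hat v$ be the blow-up at $\xi(\tau_j^*)$ and the time corresponding to $\tau_j^*$, with height $A(\tau_j^*)$. We claim that $\hat v(\cdot,0)$ is a multiple of a translate of $V_0$.

Fix $\ve>0$. By \eqref{improved} and since $E(0)=o(1)$, there is $\tau_j'\in[\tau_j^*,0]$ with $\tau_j'-\tau_j^*\le1/\ve$ and $E(\tau_j')\le\ve$. By \eqref{key}, $\gamma(\tau_j')\le C_1\ve+o(1)$. Let $v_\ve$ be the blow-up defined in the same way at $\tau_j'$, along a further subsequence.

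On $[\tau_j^*,\tau_j']$ the height $A$ changes by a bounded factor. So $r_j(A)$ changes by a factor $1+o(1)$, and the elapsed time is a bounded multiple of $A^{1-m_j}r_j(A)^2$. By \eqref{boot} the center moves by at most $(e+o(1))r_j(A)$. Hence $\hat v(\cdot,0)$ is a multiple of $v_\ve(\cdot-x_\ve,t_\ve)$ for some $|x_\ve|\le e$ and $t_\ve\le0$. Lemma \ref{lem-monotone} now gives
\begin{equation}\label{transfer}
\Lambda[\hat v(\cdot,0)](x_\ve)=\Lambda[v_\ve(\cdot,t_\ve)](0)\le\Lambda[v_\ve(\cdot,0)](0).
\end{equation}

By Fatou's lemma, $v_\ve(x,0)=(V_0w_\ve^{m_s})(x/\ell_\ve)$, where
\[
e^{-1}\le\ell_\ve\le e^{C_1\ve},\qquad \int P(w_\ve)^2F_0V_0\,dy\le2\ve .
\]
The functions $\log v_\ve(\cdot,0)$ are uniformly Lipschitz and bounded at the origin. So along a sequence $\ve\to0$, $v_\ve(\cdot,0)$ converges locally uniformly to $V_0(\cdot/\ell)$ for some $\ell\le1$. By upper semicontinuity, the right hand side of \eqref{transfer} has upper limit at most $1$. The claim follows from Theorem \ref{thm-liouville}(b).

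\medskip
\noindent{\bf Step 4.} By Step 3, $w(\cdot,\tau_j^*)$ converges locally uniformly to
\[
w^*(y)=e^{-q_0}\,\frac{F_0(e^{q_1}y+q_2)}{F_0(y)}\qquad\mbox{for some }q=(q_0,q_1,q_2)\in\R^{n+2}.
\]
Both \eqref{orth} and \eqref{exit} pass to the limit. The quadratic polynomial $(F_0w^*)^{-2/(n+2)}$ differs from $1+|y|^2$ by $O(\delta)$ on $B_1$, so $|q|\le C\delta$. Thus $w^*=1+\zeta_q+O(|q|^2)$ uniformly in $\R^n$, where $\zeta_q$ and $\mu$ now refer to $m=m_s$. We have $P(w^*)=w^*-1$ for $|y|\le1/\delta$, and $|P(w^*)|\le|w^*-1|$ everywhere. By Lemma \ref{lem-linear},
\[
0=\int P(w^*)\,\zeta_q\,d\mu\ge c|q|^2-C\delta|q|^2 .
\]
For small $\delta$ this forces $q=0$, that is $w^*\equiv1$. This contradicts \eqref{exit}.
\end{proof}

\subsection{Local solutions}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-reg}}]
By approximation and a slight rescaling we may assume that $u$ is smooth and positive. By Proposition \ref{prop-grad}(a), translation and parabolic scaling, $\omega(u)|\D\log u|\le C$ in $Q_{3/2}$. Fix $(x_0,t_0)\in Q_1$, let $A=u(x_0,t_0)$ and $r=c_0\,\omega(A)$, and put
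\[
\tilde u(x,t)=A^{-1}u(x_0+rx,\,t_0+A^{1-m}r^2t),\qquad (x,t)\in Q_2 .
\]
Then $\tilde u(0,0)=1$, and $|\D\log\tilde u|\le Cc_0$ wherever $\frac1{16}\le\tilde u\le16$. Fix $c_0$ small. Then $\tilde u(\cdot,t)$ varies by at most a factor $2$ on $B_2$ as soon as it takes a value in $[\frac14,4]$ there.

In particular the mean of $\tilde u(\cdot,0)$ with the weight $\varphi$ of the Appendix lies in $[\frac12,2]$. By \eqref{HP}, the mean of $\tilde u(\cdot,t)$ lies in $[\frac14,4]$ for $-c\le t\le0$. Hence $\frac18\le\tilde u\le8$ in $B_2\times[-c,0]$. The interior estimates of \cite{LSU} bound all derivatives of $\tilde u$ at $(0,0)$, and this is \eqref{reg}. The last assertions follow from \eqref{reg} and \eqref{theta}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-rate}}]
By \eqref{reg}, $|u_t|\le Cu^m\omega(u)^{-2}$. So $u^{1-m}\omega(u)^2$ is Lipschitz in $t$, and $u^{1-m}\omega(u)^2\le C|t|$. For $m\ne m_s$ this is the stated bound. For $m=m_s$ we may assume $u^{1-m}\ge|t|$. Then $\log(e/u)\le C\log(e/|t|)$, and the bound follows.

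After rescaling, the three rates are attained respectively by the separable solution of the Dirichlet problem in a ball \cite{BH}, by the solutions in \eqref{GK}, and by the solution of the second kind.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-harnack}}]
If $m>m_s$, then $|\D u|\le Cu$ in $Q_1$ by Theorem \ref{thm-reg}, and (b) follows. If $u(\cdot,0)\equiv0$, then \eqref{HP} gives $\inf_{B_1}u(\cdot,t)\le C|t|^{1/(1-m)}$, so (b) implies (c). Statement (c) fails for $m=m_s$ by \eqref{GK}. It fails for every $m<m_s$, because then the solution of the second kind has $0<\alpha_*<\frac1{1-m}$.
\end{proof}

\subsection{Solutions in the whole space}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-global}}]
By scaling and a translation in time we may assume that $0\le u\le1$ in $\R^n\times(-1,0]$ and $u(\cdot,0)\equiv0$.

(a) Apply Proposition \ref{prop-grad}(b) to approximations of $u$ with positive infimum, and repeat the proof of Theorem \ref{thm-reg} with $\omega(u)=u^\theta$. The cylinders used there remain in the domain when $\theta<0$, because $A^{1-m}r^2=c_0^2A^{1/\alpha_*}\le c_0^2$. We obtain $|\partial_tu^{1/\alpha_*}|\le C$ for $t\ge-\frac12$, and hence $u\le C|t|^{\alpha_*}$. The solution of the second kind attains this rate.

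(b) For $0<s\le1$ let $\Phi(s)$ be the supremum of $u$ over $\R^n\times(-s,0]$ and over all solutions normalized as above. By scaling, $\Phi(s_1s_2)\le\Phi(s_1)\Phi(s_2)$. So it suffices to find one $s$ with $\Phi(s)<s^{1/(1-m)}$.

If there is none, there are solutions $u_j$ and points $(x_j,t_j)$ with $t_j\uparrow0$ and $A_j=u_j(x_j,t_j)\ge\frac12|t_j|^{1/(1-m)}$. By Theorem \ref{thm-rate}, $A_j\to0$. By Theorem \ref{thm-reg}, $|\D u_j|\le Cu_j$ for $t\ge-\frac12$. As in the proof of Lemma \ref{lem-compact}, $u_j>0$ for $-\frac12\le t\le t_j$. By that lemma and Theorem \ref{thm-liouville}(a), applied after a dilation, a subsequence of
\[
A_j^{-1}u_j(x_j+x,\,t_j+A_j^{1-m}t)
\]
converges to $1$ locally uniformly for $t\le0$. But these solutions vanish at a time at most $2$. By \eqref{HP} their means over $B_R$ at time $0$ are at most $CR^{-2/(1-m)}$. This is a contradiction for large $R$.
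\end{proof}

\appendix
\section{Comparison principle}

For completeness we recall an argument of M.A.~Herrero and M.~Pierre \cite{HP}. Let $0\le\eta\in C_c^\infty(B_2)$ with $\eta=1$ on $B_1$, and let $\varphi=\eta^{2/(1-m)}$. Then $|\La\varphi|\le C\varphi^m$. For $q\ge0$ put
\[
M_R[q]=R^{-n}\int q(x)\varphi(x/R)\,dx .
\]
By H\"older's inequality, $R^{-n}\int q^m|\La(\varphi(x/R))|\,dx\le CR^{-2}M_R[q]^m$. Hence any solution in $B_{2R}\times I$ satisfies
\begin{equation}\label{HP}
\big|M_R[u(\cdot,t)]^{1-m}-M_R[u(\cdot,s)]^{1-m}\big|\le CR^{-2}|t-s|\qquad\forall\,s,t\in I .
\end{equation}
The constant is locally uniform in $m\in(0,1)$.

\begin{lemma}\label{lem-comp}
Let $\Omega$ be $\R^n$ or the exterior of a ball. Let $v_1,v_2$ be continuous in $\overline\Omega\times[t_1,t_2]$, and smooth and positive for $t>t_1$. Suppose that $v_1\le v_2$ at $t=t_1$ and on $\partial\Omega$, and that
\[
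\partial_t(v_1^p-v_2^p)\le\La(v_1-v_2)\qquad\mbox{in }\{v_1>v_2\}.
\]
Then $v_1\le v_2$ in $\Omega\times[t_1,t_2]$.
\end{lemma}

\begin{proof}
Extend $q=(v_1^p-v_2^p)_+$ and $g=(v_1-v_2)_+$ by zero outside $\Omega$. Then $g\le q^m$, and Kato's inequality gives $q_t\le\La g$ in the sense of distributions in $\R^n\times(t_1,t_2)$. As above, $M_R[q(\cdot,t)]^{1-m}\le CR^{-2}(t-t_1)$.

The continuous function $W=\int_{t_1}^{t_2}g\,dt\ge0$ satisfies $\La W\ge q(\cdot,t_2)\ge0$. By H\"older's inequality its mean over $B_R$ is at most $CR^{-2m/(1-m)}$. Since $W$ is subharmonic, $W\equiv0$.
\end{proof}

\begin{thebibliography}{BBDGV}

\bibitem[BC]{BC} P.~B\'enilan and M.G.~Crandall, \emph{Regularizing effects of homogeneous evolution equations}, in: Contributions to Analysis and Geometry, Johns Hopkins Univ. Press, 1981, 23--39.

\bibitem[BH]{BH} J.G.~Berryman and C.J.~Holland, \emph{Stability of the separable solution for fast diffusion}, Arch. Rational Mech. Anal. 74 (1980), 379--388.

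\bibitem[BBDGV]{BBDGV} A.~Blanchet, M.~Bonforte, J.~Dolbeault, G.~Grillo and J.L.~V\'azquez, \emph{Asymptotics of the fast diffusion equation via entropy estimates}, Arch. Ration. Mech. Anal. 191 (2009), 347--385.

\bibitem[BF]{BF} M.~Bonforte and A.~Figalli, \emph{The Cauchy--Dirichlet problem for the fast diffusion equation on bounded domains}, arXiv:2308.08394.

\bibitem[BV]{BV} M.~Bonforte and J.L.~V\'azquez, \emph{Positivity, local smoothing, and Harnack inequalities for very fast diffusion equations}, Adv. Math. 223 (2010), 529--578.

\bibitem[CMR]{CMR} C.~Collot, F.~Merle and P.~Rapha\"el, \emph{Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions}, Comm. Math. Phys. 352 (2017), 215--285.

\bibitem[DaK]{DaK} B.E.J.~Dahlberg and C.E.~Kenig, \emph{Non-negative solutions to fast diffusions}, Rev. Mat. Iberoamericana 4 (1988), 11--21.

\bibitem[DK]{DK} P.~Daskalopoulos and C.E.~Kenig, \emph{Degenerate Diffusions}, EMS Tracts in Mathematics 1, 2007.

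\bibitem[DKS]{DKS} P.~Daskalopoulos, J.~King and N.~Sesum, \emph{Extinction profile of complete non-compact solutions to the Yamabe flow}, arXiv:1306.0859.

\bibitem[DS]{DS} P.~Daskalopoulos and N.~Sesum, \emph{On the extinction profile of solutions to fast diffusion}, J. Reine Angew. Math. 622 (2008), 95--119.

\bibitem[dPS]{dPS} M.~del Pino and M.~S\'aez, \emph{On the extinction profile for solutions of $u_t=\Delta u^{(N-2)/(N+2)}$}, Indiana Univ. Math. J. 50 (2001), 611--628.

\bibitem[DGV]{DGV} E.~DiBenedetto, U.~Gianazza and V.~Vespri, \emph{Harnack's Inequality for Degenerate and Singular Parabolic Equations}, Springer, 2012.

\bibitem[DiK]{DiK} E.~DiBenedetto and Y.C.~Kwong, \emph{Harnack estimates and extinction profile for weak solutions of certain singular parabolic equations}, Trans. Amer. Math. Soc. 330 (1992), 783--811.

\bibitem[DKV]{DKV} E.~DiBenedetto, Y.C.~Kwong and V.~Vespri, \emph{Local space-analyticity of solutions of certain singular parabolic equations}, Indiana Univ. Math. J. 40 (1991), 741--765.

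\bibitem[FVW]{FVW} M.~Fila, J.L.~V\'azquez and M.~Winkler, \emph{A continuum of extinction rates for the fast diffusion equation}, Commun. Pure Appl. Anal. 10 (2011), 1129--1147.

\bibitem[GK]{GK} V.A.~Galaktionov and J.R.~King, \emph{Fast diffusion equation with critical Sobolev exponent in a ball}, Nonlinearity 15 (2002), 173--188.

\bibitem[GP]{GP} V.A.~Galaktionov and L.A.~Peletier, \emph{Asymptotic behaviour near finite-time extinction for the fast diffusion equation}, Arch. Rational Mech. Anal. 139 (1997), 83--98.

\bibitem[HP]{HP} M.A.~Herrero and M.~Pierre, \emph{The Cauchy problem for $u_t=\Delta u^m$ when $0<m<1$}, Trans. Amer. Math. Soc. 291 (1985), 145--158.

\bibitem[Hui]{Hui} K.M.~Hui, \emph{A matching construction of self-similar profiles for the fast diffusion equation}, arXiv:2505.24131.

\bibitem[HK]{HK} K.M.~Hui and S.~Kim, \emph{Vanishing time behavior of solutions to the fast diffusion equation}, arXiv:1811.04410.

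\bibitem[K]{K} J.R.~King, \emph{Self-similar behaviour for the equation of fast nonlinear diffusion}, Phil. Trans. Roy. Soc. London Ser. A 343 (1993), 337--375.

\bibitem[LSU]{LSU} O.A.~Ladyzhenskaya, V.A.~Solonnikov and N.N.~Uraltseva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem[LZ]{LZ} Y.Y.~Li and L.~Zhang, \emph{Liouville-type theorems and Harnack-type inequalities for semilinear elliptic equations}, J. Anal. Math. 90 (2003), 27--87.

\bibitem[LZhu]{LZhu} Y.Y.~Li and M.~Zhu, \emph{Uniqueness theorems through the method of moving spheres}, Duke Math. J. 80 (1995), 383--417.

\bibitem[PZ]{PZ} M.A.~Peletier and H.~Zhang, \emph{Self-similar solutions of a fast diffusion equation that do not conserve mass}, Differential Integral Equations 8 (1995), 2045--2064.

\bibitem[PQS]{PQS} P.~Pol\'a\v cik, P.~Quittner and P.~Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: Parabolic equations}, Indiana Univ. Math. J. 56 (2007), 879--908.

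\bibitem[Sa]{Sa} P.E.~Sacks, \emph{Continuity of solutions of a singular parabolic equation}, Nonlinear Anal. 7 (1983), 387--409.

\bibitem[SWZ]{SWZ} Y.~Sire, J.~Wei and Y.~Zheng, \emph{Extinction behavior for the fast diffusion equations with critical exponent and Dirichlet boundary conditions}, J. Lond. Math. Soc. 106 (2022), 855--898.

\bibitem[V]{V} J.L.~V\'azquez, \emph{Smoothing and Decay Estimates for Nonlinear Diffusion Equations}, Oxford Univ. Press, 2006.

\bibitem[X]{X} X.~Xu, \emph{Gradient estimates for $u_t=\Delta F(u)$ on manifolds and some Liouville-type theorems}, J. Differential Equations 252 (2012), 1403--1420.

\bibitem[Y]{Y} R.~Ye, \emph{Global existence and convergence of Yamabe flow}, J. Differential Geom. 39 (1994), 35--50.

\end{thebibliography}

\end{document}
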